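\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Pol}{\mathcal{P}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\PSL}{PSL}
\def\phi{\varphi}
\def\eps{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conjecture}{Conjecture}
\newtheorem{assumption}{Assumption}

\begin{document}

\title{A giant irreducible factor in the characteristic polynomial of a random tree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the factorization over~$\Q$ of the characteristic polynomial of a uniformly random tree on~$n$ labelled vertices. We show that with probability tending to one it equals~$P_nR_n$, where all irreducible factors of~$R_n$ have degree at most~$(\log n)^6$, while~$P_n$ is squarefree, has no factor of degree below~$n^{1/11}$, and has degree~$(\theta+o(1))n$ for a constant~$\theta\in(0,1)$. Assuming the Riemann hypothesis for Dedekind zeta functions, we prove that~$P_n$ is irreducible and that its Galois group has index at most~$4$ in the group of signed permutations. Under this hypothesis there is thus exactly one giant irreducible factor, and it is the minimal polynomial of the spectral radius. The proofs use products of random $2\times2$ matrices, over~$\R$ and over finite fields, along a path of the tree.
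\end{abstract}

\noindent\textbf{Keywords:} random trees, irreducible polynomials, Galois groups, products of random matrices.

\noindent\textbf{AMS classification:} 60C05, 60B20, 05C50, 11R09.

\section{Introduction}

A random integer polynomial of large degree is expected to be irreducible, with a large Galois group, unless its construction forces it to factor. For polynomials with independent bounded coefficients this was proved by Breuillard and Varj\'u~\cite{BV} under the Riemann hypothesis for Dedekind zeta functions; unconditional results can be found in~\cite{BKK,Ko}. Eberhard~\cite{Eb} treated characteristic polynomials of matrices with independent entries, under the same hypothesis in general and unconditionally for some distributions. Ferber, Jain, Sah and Sawhney~\cite{FJSS} obtained a conditional result for symmetric matrices. Bary-Soroker, Garzoni and Sodin~\cite{BGS} raised the question of what happens for matrices which depend on far fewer random variables. They answered it, again conditionally, for tridiagonal matrices, that is, for a path with random weights.

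The uniformly random tree is a basic sparse model for which the answer has to be different. Such a tree contains many copies of every fixed branch, and two equal branches at one vertex split off a factor of the characteristic polynomial. As a result every eigenvalue of every finite tree occurs with multiplicity proportional to the number of vertices, see Bhamidi, Evans and Sen~\cite{BES}. By a theorem of Salez~\cite{Sa1} these numbers are all the totally real algebraic integers. The eigenvalue~$0$ alone takes about~$13.4\%$ of the spectrum~\cite{BG}. Trees with an irreducible characteristic polynomial are therefore rare, and the existence of infinitely many was the subject of a conjecture settled in~\cite{AM}. The multiplicity of a fixed eigenvalue is well understood~\cite{Sa2}, but we know of no result describing what is left when the small factors are removed.

In this paper we answer the question of~\cite{BGS} for random trees. We show unconditionally that what is left is a squarefree polynomial of linear degree, separated from the small factors by a wide gap in the degrees of the factors. Under the hypothesis used in~\cite{BV,BGS} we show that it is irreducible.

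We now fix the setting. For a finite forest~$t$ with~$|t|$ vertices and adjacency matrix~$A$, let~$\phi_t(x)=\det(x-A)$, with~$\phi_\emptyset=1$. Let~$T_n$ be uniformly distributed on the~$n^{n-2}$ trees with vertex set~$\{1,\dots,n\}$. The following terminology is taken from~\cite{Sa2}.

\begin{definition}
A tree~$t$ is \emph{$\lambda$-prime}, and~$\lambda$ is a \emph{prime eigenvalue} of~$t$, if~$\phi_t(\lambda)=0$ and~$\phi_{t-v}(\lambda)\ne0$ for every vertex~$v$. We put
$$
P_n(x)=\prod_{\lambda:\ T_n\text{ is $\lambda$-prime}}(x-\lambda),\qquad R_n=\phi_{T_n}/P_n .
$$
\end{definition}

The set of prime eigenvalues is closed under algebraic conjugation, so~$P_n,R_n\in\Z[x]$. It is symmetric about~$0$ because forests are bipartite, and it contains the spectral radius by the Perron--Frobenius theorem. For~$n\ge2$ it does not contain~$0$, since a null vector of~$A$ vanishes at the neighbour of a leaf. Hence~$P_n$ has even degree~$2m$, and its Galois group is a subgroup of the group~$C_2\wr S_m=C_2^m\rtimes S_m$ of signed permutations. We formulate the expectation described above, in the case of trees, as follows.

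\begin{conjecture}\label{conj}
There is a constant~$\theta\in(0,1)$ such that, with probability tending to one,
\begin{itemize}
\item[(i)] every irreducible factor of~$R_n$ has degree at most a fixed power of~$\log n$;
\item[(ii)] $\deg P_n=(\theta+o(1))n$;
\item[(iii)] $P_n$ is irreducible, and its Galois group has index at most~$4$ in~$C_2\wr S_m$.
\end{itemize}
\end{conjecture}

We prove~(i) and~(ii) unconditionally. Our proof of~(iii) is conditional on

\begin{assumption}\label{erh}
For every number field, all non-trivial zeros of its Dedekind zeta function have real part~$1/2$.
\end{assumption}

The reason for singling out prime eigenvalues is the next statement, which is essentially contained in~\cite{Ne,Sa2}. A \emph{branch} of a tree is one of the two components obtained by deleting an edge.

\begin{proposition}\label{prime}
Let~$\lambda$ be an eigenvalue of a tree~$t$.
\begin{itemize}
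\item[(a)] $\lambda$ is prime if and only if it has an eigenvector without zero entries. In this case~$\lambda$ is simple.
\item[(b)] If~$\lambda$ is not prime, then~$t$ has two disjoint $\lambda$-prime branches.
\end{itemize}
\end{proposition}
\begin{proof}
(a) An eigenvector which vanishes at~$v$ is an eigenvector of~$t-v$. So the eigenvectors of a prime eigenvalue vanish nowhere, and the eigenspace is a line. Conversely, let~$\psi$ be an eigenvector without zeros. Let~$\chi$ solve the eigenvalue equation on~$t-v$, and put~$\chi(v)=0$. The flow~$J(u,w)=\psi(u)\chi(w)-\psi(w)\chi(u)$ on the edges of~$t$ has zero divergence at every~$u\ne v$. Removing leaves other than~$v$ one at a time, we get~$J=0$. Thus~$\chi/\psi$ is constant, and~$\chi=0$.

(b) Take any eigenvector. By~(a) it has a zero entry, and every component of its support is $\lambda$-prime. Call a vertex outside the support a boundary vertex if it has a neighbour in the support. By the eigenvalue equation it then has at least two. The components and the boundary vertices are the nodes of a bipartite forest with at least one edge, in which boundary vertices have degree at least~$2$. So two of the components are leaves of this forest. Each of them is joined to the rest of~$t$ by exactly one edge.
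\end{proof}

We shall use two standard descriptions of a tree. The first is the recursion for the resolvent. Let~$E_\lambda$ be the orthogonal projection onto~$\ker(A-\lambda)$. For a tree~$t$ with root~$\rho$, in which the children of~$\rho$ carry the rooted subtrees~$s_1,\dots,s_r$, we have
\begin{equation}\label{green}
G_t(x):=\frac{\phi_{t-\rho}(x)}{\phi_t(x)}=\sum_\lambda\frac{E_\lambda(\rho,\rho)}{x-\lambda},
\qquad
q_t(x):=\frac1{G_t(x)}=x-\sum_{i=1}^rG_{s_i}(x).
\end{equation}
All poles of~$G_t$ are simple and have positive residues, so poles never cancel in the last sum. Whenever~$T_n$ is regarded as rooted, its root is an independent uniform vertex.

The second is Joyal's decomposition~\cite{Jo}. Choose independent uniform vertices~$u,w$ of~$T_n$ and delete the edges of the path~$u=v_1,v_2,\dots,v_\ell=w$. This leaves trees~$t_1,\dots,t_\ell$ rooted at~$v_1,\dots,v_\ell$, which we consider up to isomorphism and call the \emph{spine sequence}. Let~$\tau$ be the Galton--Watson tree with Poisson$(1)$ offspring, so that~$\P(\tau=t)=e^{-|t|}/|\Aut t|$. A sequence of total size~$n$ arises from exactly~$n!/\prod_i|\Aut t_i|$ of the~$n^n$ triples~$(T_n,u,w)$. Its probability is therefore
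\begin{equation}\label{spine}
\frac{n!\,e^n}{n^n}\prod_{i=1}^\ell\P(\tau=t_i)\ \le\ 3\sqrt n\,\prod_{i=1}^\ell\P(\tau=t_i).
\end{equation}
We also recall that
\begin{equation}\label{length}
\P(\ell=j)=\frac jn\prod_{i=1}^{j-1}\Bigl(1-\frac in\Bigr)\le\frac jn,
\end{equation}
that~$\P(|\tau|=s)$ is of order~$s^{-3/2}$, and that~$\tau$ conditioned on~$|\tau|=s$ has the law of the rooted tree~$T_s$.

The paper is arranged as follows. In Section~\ref{secpath} we show that a fixed real number is very unlikely to be a prime eigenvalue. Part~(i) of Conjecture~\ref{conj} and the gap in the degrees are deduced in Section~\ref{secsmall} (Theorem~\ref{thmsmall}). Part~(ii) is proved in Section~\ref{secdeg} (Theorem~\ref{thmdeg}). Part~(iii) is proved in Section~\ref{secirr} (Theorem~\ref{thmirr}), the only place where Assumption~\ref{erh} is needed. Section~\ref{secopen} lists open problems. Throughout,~$c$ and~$C$ denote positive absolute constants whose values may change from line to line.

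\section{Products of random matrices along a path}\label{secpath}

Over any field, let~$S_q$ be the projective transformation~$z\mapsto1/(q-z)$. The quotients of two such maps are unipotent:
\begin{equation}\label{quot}
a=S_\alpha^{-1}S_\beta:\ z\mapsto z+(\alpha-\beta),
\qquad
b=S_\alpha S_\beta^{-1}:\ \frac1z\mapsto\frac1z+(\alpha-\beta).
\end{equation}
Passing to such quotients is a known way to show that random matrices generate a large group; see for instance~\cite{NV} over~$\R$ and~\cite{BGS} over~$\F_p$. We use it through the following inequality.

\begin{lemma}\label{twostep}
Let~$S$ be a discrete random operator of norm at most~$1$ on a real Hilbert space. Suppose that it takes each of two orthogonal values~$S_\alpha,S_\beta$ with probability at least~$\kappa$, and let~$a=S_\alpha^{-1}S_\beta$, $b=S_\alpha S_\beta^{-1}$. If
$$
\max(\|ay-y\|,\|by-y\|)\ge\eps>0\quad\text{for all unit vectors }y,
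$$
then~$\|(\E S)^2\|^2\le1-\kappa^4\eps^2$.
\end{lemma}
\begin{proof}
Let~$f$ be a unit vector,~$y=S_\beta f$, and~$Y=S'Sf$, where~$S'$ is an independent copy of~$S$. Each of the values~$S_\beta y$, $S_\alpha y$, $S_\beta by$ is taken by~$Y$ with probability at least~$\kappa^2$. The distances from the first value to the other two are~$\|ay-y\|$ and~$\|by-y\|$. Hence, for an independent copy~$Y'$ of~$Y$,
\[
\|\E Y\|^2=\E\|Y\|^2-\tfrac12\E\|Y-Y'\|^2\le1-\kappa^4\eps^2 .\qedhere
\]
\end{proof}

The coefficients~$q_{t_i}(\lambda)$ which appear along the spine may be infinite, and then there is no transfer matrix. The proof of the next proposition shows that such steps do no harm.

\begin{proposition}\label{far}
For every real~$\lambda\ne0$ and every~$h\ge1$, the probability that~$T_n$ has vertices~$u,w$ with~$\dist(u,w)\ge h$ and~$E_\lambda(u,w)\ne0$ is at most
$$
Cn^4\exp\Bigl(-\frac{ch}{1+\lambda^2}\Bigr).
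$$
\end{proposition}
\begin{proof}
Consider a tree with spine sequence~$t_1,\dots,t_\ell$. Let~$t^{(i)}$ be the subtree spanned by~$t_1,\dots,t_i$ and rooted at~$v_i$. Write~$q_i=q_{t_i}$, $g_i=G_{t^{(i)}}$ and~$g_0=0$. By~\eqref{green} and Cramer's rule,
$$
g_i=\frac1{q_i-g_{i-1}},\qquad
(x-A)^{-1}(v_1,v_\ell)=\frac{\prod_i\phi_{t_i-v_i}}{\phi_{t^{(\ell)}}}=\prod_{i=1}^\ell g_i .
$$
Suppose that~$E_\lambda(v_1,v_\ell)\ne0$, so that the last product has a pole at~$\lambda$. By~\eqref{green} the zeros and poles of~$g_i$ are simple, and~$g_i(\lambda)=0$ exactly when~$q_i$ or~$g_{i-1}$ has a pole at~$\lambda$. In particular a pole of~$g_i$ with~$i<\ell$ is cancelled by a zero of~$g_{i+1}$. It follows that~$g_\ell$ has a pole at~$\lambda$, and that every~$g_i$ with~$i\ge1$ which vanishes at~$\lambda$ is preceded by a pole of~$g_{i-1}$. So the points~$z_i=g_i(\lambda)\in\R\cup\{\infty\}$ satisfy~$z_0=0$, $z_\ell=\infty$ and
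\begin{equation}\label{chain}
z_i=S_{q_i(\lambda)}(z_{i-1})\ \text{ if }q_i(\lambda)\ne\infty,\qquad
(z_{i-1},z_i)=(\infty,0)\ \text{ if }q_i(\lambda)=\infty .
\end{equation}

Work in~$\ell^2(\R\cup\{\infty\})$ with the counting measure. For finite~$q$ regard~$S_q$ as the orthogonal operator~$\delta_z\mapsto\delta_{S_q(z)}$. Let~$S_\infty$ send~$\delta_\infty$ to~$\delta_0$ and all other~$\delta_z$ to the zero vector; it has norm~$1$. Put~$M=\E S_{q_\tau(\lambda)}$. If~$t_1,\dots,t_\ell$ are independent copies of~$\tau$, then the probability that~\eqref{chain} leads from~$0$ to~$\infty$ equals
$$
\langle\delta_\infty,M^\ell\delta_0\rangle\le\|M^2\|^{\lfloor\ell/2\rfloor}.
$$

The trees with one and two vertices give the values~$\alpha=\lambda$ and~$\beta=\lambda-1/\lambda$, each with probability at least~$e^{-2}$. Let~$a,b$ be as in~\eqref{quot}, let~$j=\lceil3|\lambda|\rceil$ and~$I=(-1,1)$, and let~$J$ be the complement of~$I$ in~$\R\cup\{\infty\}$. Since~$|j/\lambda|\ge3$, the sets~$a^jI$, $a^{-j}I$ are disjoint subsets of~$J$, and~$b^jJ$, $b^{-j}J$ are disjoint subsets of~$I$. Given a unit vector~$y$, put
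$$
\eps=\max(\|ay-y\|,\|by-y\|),\qquad \nu(Z)=\sum_{z\in Z}y(z)^2 .
$$
Each of~$a^{\pm j},b^{\pm j}$ changes the $\nu$-measure of a set by at most~$2j\eps$. Therefore
$$
\nu(J)\ge2\nu(I)-4j\eps,\qquad \nu(I)\ge2\nu(J)-4j\eps ,
$$
and adding these inequalities gives~$\eps\ge1/(8j)$. By Lemma~\ref{twostep}, $\|M^2\|\le1-c/(1+\lambda^2)$. It remains to apply~\eqref{spine} and to sum over~$h<\ell\le n$ and over the~$n^2$ pairs~$(u,w)$.
\end{proof}

The spectral radius of a tree with maximal degree~$\Delta$ is at most~$2\sqrt\Delta$, and a degree in~$T_n$ has the law~$1+{\rm Bin}(n-2,1/n)$. Hence, for every integer~$r\ge1$,
\begin{equation}\label{radius}
\P\bigl(T_n\text{ has an eigenvalue with }\lambda^2>4r\bigr)\le n/r!\,.
\end{equation}

\begin{proposition}\label{rare}
For every real~$\lambda$ we have~$\P(T_n\text{ is $\lambda$-prime})\le C\exp(-cn^{1/5})$.
\end{proposition}
\begin{proof}
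We may suppose that~$n$ is large, that~$\lambda\ne0$ and, by~\eqref{radius}, that~$\lambda^2\le4\lceil n^{1/5}\rceil$. Let~$h=\lceil n^{2/5}\rceil$. If~$\lambda$ is prime, then all entries of~$E_\lambda$ are non-zero. By Proposition~\ref{far} it is thus enough to bound the probability that the diameter of~$T_n$ is less than~$h$.

Generate~$T_n$ by the Aldous--Broder algorithm~\cite{Al1}: take independent uniform vertices~$\xi_1,\xi_2,\dots$, and for~$i\ge2$ join~$\xi_i$ to~$\xi_{i-1}$ whenever~$\xi_i$ has not appeared before. Let~$r=\lfloor n/(4h^2)\rfloor$ and split~$\xi_2,\dots,\xi_{rh+1}$ into~$r$ consecutive groups of length~$h$. Given the past, a group contains a repetition of an earlier term with probability at most~$h\cdot rh/n\le1/4$. A group without repetitions produces a path with~$h$ edges. So the probability in question is at most~$4^{-r}$.
\end{proof}

\section{Small factors}\label{secsmall}

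\begin{theorem}\label{thmsmall}
With probability~$1-O(n^{-10})$ the following hold.
\begin{itemize}
\item[(a)] Every root of~$R_n$, and in particular every multiple eigenvalue of~$T_n$, is an eigenvalue of a branch with at most~$(\log n)^6$ vertices.
\item[(b)] If~$\lambda\ne0$ is a root of~$R_n$ and~$\dist(u,w)\ge(\log n)^8$, then~$E_\lambda(u,w)=0$.
\item[(c)] Every irreducible factor of~$P_n$ has degree greater than~$n^{1/11}$.
\end{itemize}
In particular, part~(i) of Conjecture~\ref{conj} holds, and with the same probability~$\phi_{T_n}$ has no irreducible factor with degree in~$\bigl((\log n)^6,n^{1/11}\bigr]$.
\end{theorem}
\begin{proof}
Let~$k=(\log n)^6$. Prime eigenvalues are simple, so the roots of~$R_n$ are exactly the non-prime eigenvalues.

(a) If this fails, then by Proposition~\ref{prime} there are disjoint branches with vertex sets~$U,U'$ such that~$|U'|>k$ and an eigenvalue of the first branch is a prime eigenvalue of the second. Fix disjoint sets~$U,U'$ and condition on all edges not contained in~$U'$. This determines whether~$U$ and~$U'$ span branches, and it determines the tree on~$U$. If they do span branches, then the tree on~$U'$ is conditionally uniform. A tree has fewer than~$4n^2$ ordered pairs of branches, and a branch has at most~$n$ eigenvalues. By Proposition~\ref{rare}, (a) fails with probability at most~$Cn^3\exp(-ck^{1/5})=O(n^{-10})$.

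(b) At most~$k4^k$ numbers are eigenvalues of trees with at most~$k$ vertices. By~(a) and~\eqref{radius} we need only consider those of them for which~$\lambda^2\le4\lceil\log n\rceil$. By Proposition~\ref{far}, the probability that~(b) fails for one of these is at most~$Ck4^kn^4\exp(-c(\log n)^7)=O(n^{-10})$.

(c) A monic polynomial of degree at most~$D$ with all roots in~$[-n,n]$ has coefficients bounded by~$(2n)^D$. So at most~$\exp(CD^2\log n)$ numbers are roots of such polynomials with integer coefficients. Take~$D=n^{1/11}$ and apply Proposition~\ref{rare} to each of them, noting that~$2/11<1/5$.
\end{proof}

\section{Degree of the large factor}\label{secdeg}

For a rooted tree~$t$, let~$\Pol(t)$ be the set of poles of~$G_t$ and let~$d(t)=|\Pol(t)|$. Every prime eigenvalue belongs to~$\Pol(t)$. Let~$t[v]$ be the subtree formed by a vertex~$v$ and its descendants. With~$s_1,\dots,s_r$ as in~\eqref{green}, define for~$k\ge1$
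$$
\omega_k(t)=\sum_{i:\,|s_i|\ge k}|\Pol(s_i)|-\Bigl|\bigcup_{i:\,|s_i|\ge k}\Pol(s_i)\Bigr|,\qquad \omega=\omega_1 .
$$
Then~$0\le\omega_k\le\omega$ and
\begin{equation}\label{pairs}
\omega_k(t)\le\sum_{i<j:\ |s_i|,|s_j|\ge k}|\Pol(s_i)\cap\Pol(s_j)| .
\end{equation}
If~$\sum_iG_{s_i}=F/H$ in lowest terms, then~$\deg H=|\bigcup_i\Pol(s_i)|$, and~$G_t=H/(xH-F)$ is again in lowest terms. Hence
\begin{equation}\label{drec}
d(t)=1+\Bigl|\bigcup_i\Pol(s_i)\Bigr|,\qquad\text{and by induction}\qquad d(t)=|t|-\sum_{v\in t}\omega(t[v]).
\end{equation}
The first identity also shows that~$d(t)$ exceeds the height of~$t$.

\begin{theorem}\label{thmdeg}
Part~(ii) of Conjecture~\ref{conj} holds with~$\theta=1-\E\,\omega(\tau)$. That is,~$0<\theta<1$ and~$n^{-1}\deg P_n\to\theta$ in probability.
\end{theorem}

The proof rests on the fact that independent trees share few poles.

\begin{lemma}\label{common}
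\begin{itemize}
\item[(a)] The expected number of non-prime eigenvalues of~$T_s$ which belong to~$\Pol(T_s)$ is at most~$C\log^{16}(2s)$.
\item[(b)] If~$T_s$ and~$T'_{s'}$ are independent uniform rooted trees, then
$\E|\Pol(T_s)\cap\Pol(T'_{s'})|\le C\log^{16}(s+s')$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) The vectors~$E_\lambda\delta_\rho$ with~$\lambda\in\Pol(T_s)$ are non-zero and orthogonal. On the event of Theorem~\ref{thmsmall}, those for which~$\lambda$ is non-zero and non-prime are supported in the ball of radius~$h=(\log s)^8$ about~$\rho$. Their number is then at most the size of this ball, whose expectation is at most~$(h+2)^2$ by~\eqref{length}. The value~$\lambda=0$ and the complementary event contribute~$O(1)$.

(b) Let~$s\le s'$. Common poles which are not prime eigenvalues of~$T'_{s'}$ are covered by~(a). Conditioning on~$T_s$ and using Proposition~\ref{rare}, we see that the expected number of the others is at most~$Cs\exp(-c(s')^{1/5})\le C$.
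\end{proof}

\begin{proposition}[Aldous~\cite{Al2}]\label{fringe}
For each finite rooted tree~$t$, the proportion of vertices~$v$ of~$T_n$ for which~$T_n[v]$ is isomorphic to~$t$ converges in probability to~$\P(\tau=t)$.
\end{proposition}

\begin{lemma}\label{lln}
If~$f$ is a function on isomorphism classes of rooted trees and~$0\le f\le\omega$, then~$\E f(\tau)<\infty$ and~$n^{-1}\sum_vf(T_n[v])\to\E f(\tau)$ in probability.
\end{lemma}
\begin{proof}
Given their vertex sets, the subtrees at the children of the root of~$T_s$ are independent uniform rooted trees. The degree of the root has bounded second moment. So~\eqref{pairs} and Lemma~\ref{common} give~$\E\,\omega(T_s)\le C\log^{16}(2s)$, and therefore~$\E\,\omega(\tau)<\infty$.

By Cayley's and Stirling's formulas, the expected number of vertices~$v$ with~$|T_n[v]|=s$ is
$$
\binom ns\frac{s^{s-1}(n-s)^{n-s}}{n^{n-1}}\le\frac{Cn^{3/2}}{s^{3/2}(n-s+1)^{1/2}},
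$$
and given its vertex set such a subtree is uniform. Separating the sizes~$s\le n/2$ and~$s>n/2$, we obtain
$$
\frac1n\,\E\sum_{v:\ |T_n[v]|>k}\omega(T_n[v])\le C\sum_{s>k}\frac{\log^{16}(2s)}{s^{3/2}}+\frac{C\log^{16}(2n)}{\sqrt n}.
$$
Apply Proposition~\ref{fringe} to the finitely many trees of size at most~$k$, and then let~$k\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmdeg}]
By~\eqref{drec} and Lemma~\ref{lln}, $d(T_n)/n\to\theta$ in probability. By Lemma~\ref{common}(a) the same holds for~$n^{-1}\deg P_n$. A root with two leaves as its children has~$\omega=1$, so~$\theta<1$. It remains to prove that~$\theta>0$.

Fix a large~$k$, let~$n\ge k$, and call~$v$ large if~$|T_n[v]|\ge k$. By~\eqref{drec}, $d(T_n[v])$ is at least the sum of~$d(T_n[w])$ over the large children~$w$ of~$v$, minus~$\omega_k(T_n[v])$. Iterating from the root gives
$$
d(T_n)\ge\sum_{\substack{v\text{ large}\\ \text{with no large child}}}d(T_n[v])-\sum_v\omega_k(T_n[v]).
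$$
Let~$\mathcal B_k$ be the finite set of trees whose root has exactly two children, both carrying subtrees with size in~$[k/2,k)$. Every~$v$ with~$T_n[v]\in\mathcal B_k$ appears in the first sum. Dividing by~$n$ and using Proposition~\ref{fringe} and Lemma~\ref{lln}, we get
$$
\theta\ge\E\bigl[d(\tau);\ \tau\in\mathcal B_k\bigr]-\E\,\omega_k(\tau).
$$
We have~$\P(\tau\in\mathcal B_k)\ge c/k$. By~\eqref{length} the expected height of~$T_s$ is at least~$c\sqrt s$ for~$s\ge2$. Since~$d$ exceeds the height, the first term is at least~$ck^{-1/2}$. On the other hand, by~\eqref{pairs} and Lemma~\ref{common}(b),
$$
\E\,\omega_k(\tau)\le C\sum_{s,s'\ge k}\frac{\log^{16}(s+s')}{(ss')^{3/2}}\le\frac{C\log^{16}k}{k}.
$$
The difference is positive when~$k$ is large enough.
\end{proof}

\begin{remark}\rm
The constant~$\theta$ is the mass of the non-atomic part of the limiting eigenvalue distribution~$\mu$ of~$T_n$. Indeed, let~$N_t(\lambda)$ be the number of~$i$ with~$\lambda\in\Pol(s_i)$, so that~$\omega(t)=\sum_\lambda(N_t(\lambda)-1)_+$. From~$\phi_t=\prod_vq_{t[v]}$ we see that the multiplicity of~$\lambda$ in~$t$ is~$\mathbf 1_{\lambda\in\Pol(t)}+\sum_v(N_{t[v]}(\lambda)-1)_+$. Normalized multiplicities converge to the atoms of~$\mu$, see~\cite[Theorem~1]{Sa2}. So Lemma~\ref{lln} gives~$\mu(\{\lambda\})=\E(N_\tau(\lambda)-1)_+$, and the atoms have total mass~$1-\theta$. The positivity of~$\theta$ cannot be taken from the criterion of~\cite{BSV}, which requires a local limit with at least two ends.
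\end{remark}

\section{Irreducibility}\label{secirr}

\begin{theorem}\label{thmirr}
Under Assumption~\ref{erh}, part~(iii) of Conjecture~\ref{conj} holds as well. In particular, with probability tending to one,~$\phi_{T_n}$ has exactly one irreducible factor of degree greater than~$(\log n)^6$. This factor has multiplicity one and degree~$(\theta+o(1))n$, and it is the minimal polynomial of the spectral radius.
\end{theorem}

We follow the method of Breuillard and Varj\'u~\cite{BV}, who count Galois orbits by counting roots modulo primes. The use of Helfgott's theorem to equidistribute transfer matrices is due to~\cite{BGS}, where the same subgroups of~$C_2\wr S_m$ appear for weighted paths. For trees there are two additional points. The randomness must be extracted without changing the number of vertices, and the many roots of~$R_n$ must not enter the count.

\subsection{Two trees with seven vertices}

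Let~$t^0$ be the path with seven vertices, rooted at its middle. Let~$t^1$ be the tree whose root has four children, three of which are leaves, while the fourth has two leaves as its children. Both trees have seven vertices, and~\eqref{green} gives
$$
q_{t^0}=x-\frac1x-\frac{x}{x^2-2},\qquad q_{t^1}=x-\frac3x-\frac{x}{x^2-2},
$$
so that
\begin{equation}\label{diff}
q_{t^0}-q_{t^1}=2/x .
\end{equation}
Moreover~$\phi_{t^0-\rho}=x^2(x^2-2)^2$ and~$\phi_{t^1-\rho}=x^4(x^2-2)$, while~$|\Aut t^0|=2$ and~$|\Aut t^1|=12$.

In the spine sequence of~$T_n$, call a pair of indices~$(2j-1,2j)$ a \emph{block} if~$t_{2j-1}$ and~$t_{2j}$ both belong to~$\{t^0,t^1\}$. Let~$B$ be the number of blocks. Let~$\mathcal F$ be the $\sigma$-field generated by~$\ell$, the positions of the blocks and the trees outside the blocks. By the product formula in~\eqref{spine}, given~$\mathcal F$ the~$2B$ trees in the blocks are independent, and each is equal to~$t^0$ with probability~$6/7$ and to~$t^1$ with probability~$1/7$.

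By~\eqref{length}, $\P(\ell<n^{1/3})\to0$. For~$\ell$ independent copies of~$\tau$ the number of blocks is binomial with mean of order~$\ell$. If~$\ell\ge n^{1/3}$ and~$n$ is large, this number is less than~$n^{1/4}$ with probability at most~$e^{-c\ell}$. Together with~\eqref{spine} this gives
\begin{equation}\label{blocks}
\P(B\ge n^{1/4})\to1 .
\end{equation}

\subsection{Roots modulo a prime}

\begin{proposition}[Helfgott~\cite{He}, combined with {\cite[Lemma~5.4]{BS}}]\label{diam}
For every prime~$p\ge5$, the Cayley graph of~$\PSL_2(\F_p)^4$ with respect to any symmetric generating set has diameter at most~$C(\log p)^C$.
\end{proposition}

Define the $\mathcal F$-measurable polynomial
$$
W(x)=x(x^2-2)\prod_{i\text{ not in a block}}\phi_{t_i-v_i}(x).
$$
Call~$(x_1,\dots,x_4)\in\F_p^4$ \emph{admissible} if the squares~$x_j^2$ are distinct and~$W(x_j)\ne0$ for all~$j$. Let~$Z_p$ be the number of admissible quadruples all of whose entries are roots of~$\phi_{T_n}$ modulo~$p$.

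\begin{proposition}\label{modp}
For every prime~$p\ge5$,
$$
\E[Z_p\mid\mathcal F]\le1+p^4\exp\bigl(-cB(\log p)^{-C}\bigr).
$$
\end{proposition}
\begin{proof}
Condition on~$\mathcal F$ and fix an admissible quadruple. Let~$x$ be one of its entries. None of the polynomials~$\phi_{t_i-v_i}$ vanishes at~$x$, whichever trees occupy the blocks. Let~$t^{(i)}$ be as in the proof of Proposition~\ref{far}. Expanding the determinant along the edge~$v_{i-1}v_i$ shows that the numbers~$K_i=\phi_{t^{(i)}}(x)/\prod_{j\le i}\phi_{t_j-v_j}(x)$ satisfy
$$
K_i=q_{t_i}(x)K_{i-1}-K_{i-2},\qquad K_0=1,\quad K_{-1}=0 .
$$
Considering the ratios~$K_{i-1}/K_i$, we see that~$\phi_{T_n}(x)=0$ if and only if~$S_{q_{t_\ell}(x)}\circ\dots\circ S_{q_{t_1}(x)}$ maps~$0$ to~$\infty$.

Let each~$t_i$ act on~$(\F_p\cup\{\infty\})^4$, by~$S_{q_{t_i}(x_j)}$ in the $j$-th coordinate. Denote by~$S^{(0)},S^{(1)}$ the orthogonal operators on real functions induced by~$t^0,t^1$, and put~$M=\frac67S^{(0)}+\frac17S^{(1)}$. The conditional probability that all four entries are roots is
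\begin{equation}\label{product}
\langle\delta_{(\infty,\infty,\infty,\infty)},\ U_BM^2U_{B-1}\cdots U_1M^2U_0\,\delta_{(0,0,0,0)}\rangle ,
\end{equation}
where~$U_0,\dots,U_B$ are permutation operators determined by~$\mathcal F$. All these operators fix the constants and preserve the space~$\mathcal H$ of functions with zero sum.

By~\eqref{quot} and~\eqref{diff}, the two quotients of~$S^{(0)}$ and~$S^{(1)}$ come from the elements
$$
a=\left(\begin{pmatrix}1&2/x_j\\0&1\end{pmatrix}\right)_{j\le4},\qquad
b=\left(\begin{pmatrix}1&0\\2/x_j&1\end{pmatrix}\right)_{j\le4}
$$
of~$\PSL_2(\F_p)^4$. We claim that they generate this group. The subgroup which they generate projects onto every factor. Suppose that its projection to the factors~$i\ne j$ is not onto. By Goursat's lemma this projection is the graph of an automorphism of~$\PSL_2(\F_p)$, that is, of conjugation by an element of~${\rm GL}_2(\F_p)$. The conjugation takes the matrices~$a_i,b_i$ to~$\pm a_j,\pm b_j$, and both signs are~$+$ because all four matrices have trace~$2$. Comparing the traces of~$a_ib_i$ and~$a_jb_j$ gives~$2+4/x_i^2=2+4/x_j^2$, contrary to admissibility. A subgroup of a product of non-abelian finite simple groups which projects onto every pair of factors is the whole product. This proves the claim.

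The group is transitive on~$(\F_p\cup\{\infty\})^4$, so the translates of a unit vector~$y\in\mathcal H$ have average zero. Some translate is therefore at distance at least~$1$ from~$y$. By Proposition~\ref{diam},
$$
\max(\|ay-y\|,\|by-y\|)\ge c(\log p)^{-C}.
$$
By Lemma~\ref{twostep}, the norm of~$M^2$ on~$\mathcal H$ is at most~$1-c(\log p)^{-C}$. Hence~\eqref{product} is at most~$(p+1)^{-4}+\exp(-cB(\log p)^{-C})$. There are at most~$p^4$ admissible quadruples.
\end{proof}

\subsection{Galois orbits}

For a number field~$L$, let~$r_L(p)$ be the number of prime ideals of norm~$p$. We need the conditional prime ideal theorem, in a form where the prime ideals of higher degree have been absorbed into the error.

\begin{proposition}[Lagarias and Odlyzko~\cite{LO}; see also {\cite[Th\'eor\`eme~4]{Se}}]\label{pit}
Under Assumption~\ref{erh}, if~$L$ has degree~$D$ and discriminant~$\Delta_L$, then for~$X\ge2$
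$$
\Bigl|\sum_{X<p\le2X}r_L(p)\log p-X\Bigr|\le C\sqrt X\,\log X\,\bigl(\log|\Delta_L|+D\log X\bigr).
$$
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thmirr}]
Let~$\mathcal G$ be the event that~$B\ge n^{1/4}$, $m\ge25$ and~$P_n(\sqrt2)\ne0$. By~\eqref{blocks} and Theorems~\ref{thmsmall} and~\ref{thmdeg}, $\P(\mathcal G)\to1$. Let~$\Gamma$ be the Galois group of~$P_n$. Let~$\Omega$ be the set of quadruples of roots of~$P_n$ with distinct squares, and let~$N$ be the number of $\Gamma$-orbits in~$\Omega$. We first show that~$\P(N=1)\to1$.

Work on~$\mathcal G$. A root of~$\phi_{t_i-v_i}$ is an eigenvalue of~$T_n-v_i$, so it is not a prime eigenvalue of~$T_n$. Thus~$P_n$ and~$W$ are coprime. Both have degree at most~$n+3$ and all roots in~$[-n,n]$. So the integer~$\mathcal D={\rm disc}(P_n)\,{\rm Res}(P_n,W)$ is non-zero, and~$\log|\mathcal D|\le Cn^2\log n$.

Choose a quadruple in each orbit, and let~$L_1,\dots,L_N$ be the fields generated by these quadruples. Each~$L_i$ has degree~$D\le n^4$, and has a basis over~$\Q$ consisting of monomials in the four roots with exponents less than~$n$. These are algebraic integers whose conjugates are bounded by~$n^{4n}$. Their discriminant is a non-zero multiple of~$\Delta_{L_i}$, and so
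$$
\log|\Delta_{L_i}|\le2\log\bigl(D!\,n^{4nD}\bigr)\le Cn^5\log n .
$$

Let~$p\ge5$ be a prime not dividing~$\mathcal D$, and let~$\sigma\in\Gamma$ be a Frobenius element at~$p$. It has exactly~$r_{L_i}(p)$ fixed points in the $i$-th orbit. Reduction modulo the corresponding prime of the splitting field is injective on the roots of~$P_n$, and it sends the roots fixed by~$\sigma$ into~$\F_p$. Since the set of roots is symmetric, distinct squares remain distinct. Since~$p\nmid{\rm Res}(P_n,W)$, no reduced root is a root of~$W$. Hence distinct fixed points of~$\sigma$ in~$\Omega$ reduce to distinct admissible quadruples, and
$$
Z_p\ge\sum_{i=1}^Nr_{L_i}(p).
$$

Take~$X=n^{20}$. For each~$L_i$ the error in Proposition~\ref{pit} is~$O(n^{15}\log^2n)$, and the primes dividing~$\mathcal D$ contribute at most~$n^4\log|\mathcal D|$ to the sum. Both quantities are~$o(X)$. Therefore, uniformly on~$\mathcal G$,
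$$
\Sigma:=\frac1X\sum_{X<p\le2X}Z_p\log p\ \ge\ (1-o(1))N .
$$
On the other hand~$B$ is $\mathcal F$-measurable, so Proposition~\ref{modp} and the prime number theorem give~$\E[\Sigma;\,B\ge n^{1/4}]\le1+o(1)$. Thus~$\E[N;\mathcal G]\le1+o(1)$. As~$N\ge1$ on~$\mathcal G$ and~$\P(\mathcal G)\to1$, we conclude that~$\P(\mathcal G\cap\{N=1\})\to1$.

On this event~$\Gamma$ is transitive on the roots of the squarefree polynomial~$P_n$, which is therefore irreducible. The image of~$\Gamma$ in~$S_m$ is $4$-transitive. By the classification of finite simple groups, a $4$-transitive group of degree~$m\ge25$ contains~$A_m$, see~\cite{Ca}.

Let~$V=\Gamma\cap C_2^m$, and suppose that~$V$ contains only constant vectors. Consider the subgroup of~$\Gamma$ preserving each of three given pairs~$\{\pm\lambda_i\}$. It is an extension of~$A_{m-3}$ or~$S_{m-3}$ by a group of order at most~$2$, so its abelianization has order at most~$4$. But by transitivity on~$\Omega$ it maps onto the group~$C_2^3$ of sign changes of these pairs, a contradiction.

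So~$V$ contains a non-constant vector~$v$, and~$V$ is invariant under~$A_m$. Choose distinct indices with~$v_i=v_j\ne v_k$. The sum of~$v$ and its image under a $3$-cycle on these indices has exactly two non-zero entries. Hence~$V$ contains all vectors of even weight, and~$|\Gamma|\ge2^{m-1}\cdot m!/2$. This proves part~(iii). The remaining assertions follow from Theorems~\ref{thmsmall} and~\ref{thmdeg}.
\end{proof}

\section{Generalizations and open problems}\label{secopen}

We have not been able to remove Assumption~\ref{erh}. Without it, Theorem~\ref{thmsmall} only shows that~$P_n$ has at most~$n^{10/11}$ irreducible factors. Even with it, we cannot decide whether the Galois group is all of~$C_2\wr S_m$.

The exponent~$6$ in Theorem~\ref{thmsmall} is not meant to be optimal. We expect the largest irreducible factor of~$R_n$ to have degree of order~$\log n$. The upper bound would follow, by the same proof, if the estimate in Proposition~\ref{rare} could be improved to~$Ce^{-cn}$. This would require using the randomness of the whole tree and not only of one path. It would also be interesting to evaluate~$\theta$.

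Other conditioned Galton--Watson trees admit a similar decomposition along a path, and we expect analogous results for them. When some degrees are forbidden, the trees~$t^0$ and~$t^1$ have to be replaced. Finally, one can ask whether the Erd\H os--R\'enyi graph with constant mean degree greater than~$1$ has a unique giant irreducible factor. Its giant component is not a chain of pieces joined by bridges, so our argument does not apply as it stands.

\end{document}
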